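\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{df}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\D}{\mathcal{D}}

\title{A theta expression of the inverse period mapping for $K3$ surfaces of degree two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We invert explicitly the period mapping for the $19$-dimensional family of $K3$ surfaces which are double planes branched along a sextic. Up to a common factor, each even theta constant of the sextic is a fourth root of a translate of one Borcherds product, evaluated at the period of the $K3$ surface. We determine all these roots and obtain from them the equations of the surface.
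\end{abstract}

\section*{Introduction}

Jacobi's theta constants recover the branch points of an elliptic curve $z^2=f(x)$ from the periods of $dx/z$, and they are infinite products. In dimension two, the counterpart of this curve is the $K3$ surface
$$
S(F):\quad z^2=F(x,y,1),\qquad \omega=\frac{dx\wedge dy}{z},
$$
where $F$ is a ternary sextic. By the Torelli theorem, the periods of $\omega$ determine $F$ up to a change of coordinates. That theorem gives no formula.

Nagano \cite{Na} found a formula for the two-parameter subfamily
\begin{equation}\label{nagano}
z^2=x^3-4y^2(4y-5)x^2+20Xy^3x+Yy^4 .
\end{equation}
He proved $X=2^55^2s_6/g_2^3$ and $Y=2^{10}5^5s_{10}/g_2^5$, where $g_2,s_6,s_{10}$ are M\"uller's Hilbert modular forms for $\mathbb{Q}(\sqrt5)$, written in theta constants. Inverse period mappings are also known for families with three moduli \cite{CD} and four moduli \cite{Mat,NS}, and families for other real quadratic fields are given in \cite{EK}. Clingher, Malmendier and Williams \cite{CMW1,CMW2} treated families with up to ten moduli. Recently Sakai \cite{Sa} conjectured a formula for the $U\oplus E_8(-1)$-polarized family, and it was proved in \cite{CMW3}. All these surfaces have Picard number at least $10$. We know of no such formula for a complete family of polarized $K3$ surfaces.

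In this paper we treat the whole family $\{S(F)\}$. It has $19$ moduli, and its very general member has Picard number one. We start from one explicit infinite product $\Psi$ of weight $40$ on the period domain. It has $2^9(2^{10}+1)$ translates $\Psi_\mu$, as many as the curve $C=\{F=0\}$ of genus $10$ has even theta constants. For every smooth sextic we prove
\begin{equation}\label{intro}
\big(\cdots:\theta[a;b](0,\tau):\cdots\big)=\big(\cdots:\Psi_\mu(\xi)^{1/4}:\cdots\big),
\end{equation}
where $\tau$ is the period matrix of $C$ and $\xi$ is the period of $S(F)$. The correspondence $\mu\leftrightarrow(a,b)$ and the phases of the roots are prescribed in Definition \ref{roots}. The right hand side then gives the equations of $S(F)$ by rational operations (Theorem \ref{main}). Singular sextics, including those of (\ref{nagano}), are obtained by continuity (Corollary \ref{rational}). We use the branch curve throughout, and we do not treat polarizations of higher degree.

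The closest earlier work on (\ref{intro}) is due to Ma and Yoshikawa \cite{MY}. In their study of analytic torsion, they determined the divisor of the product of all even theta constants of $C$ on the period domain. Our proof of Theorem \ref{thomae} uses the same two sources of zeros, and identifies each factor separately.

In Section 1 we recall the period mapping and define the $\Psi_\mu$. In Section 2 we prove the eighth power of (\ref{intro}), including the factor of proportionality up to a constant (Theorem \ref{thomae}). In Section 3 we restrict to a family of real sextics with eleven ovals and determine the roots of unity (Theorem \ref{signs}). In Section 4 we obtain the inverse period mapping.

\section{Preliminaries}

\subsection{The family of double planes}

Let $N$ and $N'$ be two copies of $U\oplus E_8(-1)$, and let $e,f$ and $e',f'$ be the standard bases of their hyperbolic planes. Set
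$$
M=N\oplus N',\qquad L=M\oplus\Z r_0,\qquad (r_0,r_0)=-2 .
$$
The dual lattice is $L^*=M\oplus\Z\,r_0/2$. For $t_0,t_1,t_2\in\C$ and $\mathbf t\in E_8^{\oplus2}\otimes\C$, put
\begin{equation}\label{xi}
\xi=\big(\tfrac12\mathbf t\cdot\mathbf t+4t_0^2-t_1t_2\big)e+f+t_1e'+t_2f'+\mathbf t+2t_0r_0 ,
\end{equation}
where the dot is the positive definite product. Then $(\xi,\xi)=0$. Let $\D$ consist of the nonzero multiples of those $\xi$ with $(\xi,\bar\xi)>0$ and ${\rm Im}\,t_1>0$. It is the cone over a domain of type IV of dimension $19$. Let $\Gamma$ be the group of isometries of $L$ preserving $\D$.

A root is a vector $r\in L$ with $(r,r)=-2$. It is called unigonal if $r\in2L^*$, and nodal otherwise. Let $\D'\subset\D$ be the complement of the hyperplanes $r^\perp$ for the unigonal roots, and let $\D^\circ$ be the complement of all root hyperplanes.

Let $\mathcal V$ be the set of ternary sextics with at most simple singularities. For $F\in\mathcal V$, we denote by $S(F)$ the minimal resolution of the double plane, and by $h$ the pull-back of a line. A marking is an isometry from $h^\perp\subset H^2(S(F),\Z)$ to $L$ which sends $[\omega]$ to a point $\xi\in\D$. We call $\xi$ the period. Multiplying $F$ by $\lambda^{-2}$ multiplies $\xi$ by $\pm\lambda$.

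\begin{prop}[\cite{Sh,Lo}, \cite{Hu}]\label{torelli}
{\rm(1)} The members of $\mathcal V$ are stable for $SL(3,\C)$, and the period mapping gives an isomorphism $\mathcal V/SL(3,\C)\simeq\D'/\Gamma$.

{\rm(2)} The roots orthogonal to $\xi$ form the root system of the singularities of $C$. In particular, $C$ is smooth if and only if $\xi\in\D^\circ$.

{\rm(3)} A point of $\D^\circ$ determines the marked surface up to a unique isomorphism, and these surfaces form a holomorphic family over $\D^\circ$.
\end{prop}

A general sextic with one node has no nontrivial projective automorphism. So, near a general point of a nodal hyperplane, we can take a slice for the action of $SL(3,\C)$ and choose $F$ as a holomorphic function of $\xi$.

The lattice $N$ has a basis of roots $\alpha_1,\dots,\alpha_{10}$ such that
\begin{equation}\label{E10}
(\alpha_j,\alpha_{j+1})=1\quad(1\le j\le8),\qquad(\alpha_3,\alpha_{10})=1,
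\end{equation}
and all other pairs are orthogonal. They are the simple roots of a Weyl chamber \cite{Vi}. Let $\alpha_1',\dots,\alpha_{10}'$ be such a basis of $N'$. These twenty roots and $r_0+e$ are nodal, and they generate $L$.

\subsection{Theta constants}

For $a,b\in\Z^g$, $\zeta\in\C^g$ and $\tau$ in the Siegel upper half space, set
$$
\theta[a;b](\zeta,\tau)=\sum_{n\in\Z^g+a/2}\exp\big(\pi i\,{}^tn\tau n+2\pi i\,n\cdot(\zeta+b/2)\big).
$$
The characteristic $[a;b]$ is even or odd according to the parity of $a\cdot b$.

Let $C$ be a curve of genus $g$. We identify the $2$-torsion of its Jacobian with $H^1(C,\FF)\simeq H_1(C,\FF)$. A theta characteristic $\kappa$ defines a quadratic form $\mathfrak q_\kappa$ on this space, and $\mathfrak q_{\kappa\otimes\eta}(x)=\mathfrak q_\kappa(x)+\eta\cdot x$. The parity of $\kappa$ is the Arf invariant of $\mathfrak q_\kappa$. The Dehn twist along a cycle $\delta$ translates $\kappa$ by $(1+\mathfrak q_\kappa(\delta))\delta$. With respect to a symplectic basis $A_j,B_j$, the characteristic of $\kappa$ is given by
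\begin{equation}\label{char}
a_j\equiv\mathfrak q_\kappa(A_j),\qquad b_j\equiv\mathfrak q_\kappa(B_j)\pmod 2
\end{equation}
(see \cite{Fay,Jo}). We write $\theta[\kappa]=\theta[a;b](0,\tau)$. It vanishes if and only if $h^0(\kappa)>0$.

\begin{prop}[Tsuyumine \cite{Ts}, see also \cite{SB}]\label{square}
On the Teichm\"uller space, every even theta constant is the square of a holomorphic function.
\end{prop}

\subsection{The infinite products $\Psi_\mu$}

Put $q_j=e^{2\pi it_j}$. Using the theta functions of genus one, we define integers $c(n,l)$ by
\begin{align}\label{jacobi}
\sum_{n,l}c(n,l)q_1^nq_0^l
&=\frac{\big(\theta[0;0]^8+\theta[0;1]^8+\theta[1;0]^8-\theta[1;1]^8\big)(t_0,t_1)}{2q_1\prod_{n\ge1}(1-q_1^n)^{24}}\\
&=q_1^{-1}+80+56(q_0+q_0^{-1})+28(q_0^2+q_0^{-2})+8(q_0^3+q_0^{-3})+O(q_1).\notag
\end{align}
The numerator is twice the theta series of $E_8$ along a primitive vector of norm $8$. So (\ref{jacobi}) is a weakly holomorphic Jacobi form of weight $-8$ and index $4$. In particular, $c(n,l)$ depends only on $16n-l^2$ and $l\bmod8$.

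Let $\varrho$ be a Weyl vector of $E_8^{\oplus2}$. At the point (\ref{xi}), set
\begin{equation}\label{Psi}
\Psi=q_0^{68}q_1^{31}q_2^{30}e^{2\pi i\varrho\cdot\mathbf t}
\prod\Big(1-q_0^lq_1^{n_1}q_2^{n_2}e^{2\pi i\mathbf k\cdot\mathbf t}\Big)^{c(n_1n_2-\mathbf k\cdot\mathbf k/2,\ l)} .
\end{equation}
The product runs over all $l,n_1,n_2\in\Z$ and $\mathbf k\in E_8^{\oplus2}$ for which $(n_2,n_1,-l,-\mathbf k\cdot\varrho)$ is lexicographically positive. Put $L_0=M\oplus2\Z r_0$.

\begin{prop}[\cite{Bo} Theorem 13.3, \cite{Gri}, \cite{Ma}]\label{borcherds}
The product {\rm(\ref{Psi})} converges in an open set near the cusp. It extends to a holomorphic function on $\D$, homogeneous of degree $-40$. Its square is invariant under the isometries of $L_0$ preserving $\D$. Its divisor is $\sum c\big((\lambda,\lambda)/2,l\big)v^\perp$, where $v=\lambda+lr_0/4$ with $\lambda\in M$ runs over the vectors of negative norm in $L_0^*$, up to sign.
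\end{prop}

The form $\Psi$ is the quasi-pullback of Borcherds' form $\Phi_{12}$ which is called $F(5)$ in \cite{Ma}. Its character on the stable orthogonal group is the determinant, and the only isometries of $L_0^*/L_0$ are $\pm1$. This accounts for the invariance of $\Psi^2$.

The group $\Gamma$ permutes the classes of $L^*\setminus L$ modulo $2L^*$. These classes are
$$
\beta_\mu=r_0/2+\mu\qquad(\mu\in M/2M).
$$
We call $\mu$ even if $(\mu,\mu)/2$ is even. Every primitive vector of $M$ is equivalent to some $e+kf$, so an even class has a representative with $(\mu,\mu)=0$. We fix one, and set
$$
g_\mu(x)=x+(x,\mu)(r_0+\mu)-(x,r_0)\mu,\qquad \Psi_\mu=\Psi\circ g_\mu .
$$
Here $g_\mu\in\Gamma$ is an Eichler transvection, and it exchanges the classes $\beta_0$ and $\beta_\mu$. The stabilizer of $\beta_0$ preserves $L_0=\{x\in L\mid(x,\beta_0)\in2\Z\}$. Hence $\Gamma$ permutes the functions $\Psi_\mu^2$ in the same way as the even classes $\beta_\mu$, and this action is transitive.

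\begin{lem}\label{divisor}
On $\D'$ we have
$$
{\rm div}\,\Psi_\mu=\sum_{\substack{\pm r\ {\rm nodal}\\(r,\beta_\mu)\ {\rm even}}}r^\perp
\ +\ 8\sum_{\substack{\pm v\in\beta_\mu+2L^*\\(v,v)=-9/2}}v^\perp .
$$
No hyperplane of the second sum which meets $\D'$ is a root hyperplane.
\end{lem}

\begin{proof}
We may assume $\mu=0$. By (\ref{jacobi}), the vectors $v'=\lambda+lr_0/4$ which contribute to the divisor are of four kinds:
$$
\begin{array}{c|cccc}
l\bmod 8&0&\pm1&\pm2&\pm3\\ \hline
(v',v')&-2&-1/8&-1/2&-9/8\\
\text{multiplicity}&1&56&28&8
\end{array}
$$
The first kind consists of the roots in $L_0$, which are nodal. For the second and third kinds, $4v'$ and $2v'$ respectively are unigonal roots. For the fourth kind, $v=2v'$ runs over the vectors of norm $-9/2$ in $\beta_0+2L^*$. If such a $v$ is proportional to a root $r$, then $v=\pm3r/2$, and so $r\in2L^*$.
\end{proof}

\section{The period of $S(F)$ and the branch curve}

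In this section $S=S(F)$ is a marked surface with period $\xi\in\D^\circ$. We identify $C$ with the fixed curve of the covering involution $\iota$. Its class on $S$ is $3h$.

\subsection{The theta characteristics $\kappa_\mu$}

Theta characteristics of $C$ are related to Brauer classes on $S$ (van Geemen \cite{vG}). We need the following direct form of this relation.

Take $E\in H^2(S,\Z)$ and put $d=(E,h)$. Let $\mathcal E$ be a topological line bundle with $c_1(\mathcal E)=E$. The lines $\mathcal E_p\otimes\mathcal E_{\iota(p)}$ form a line bundle ${\rm Nm}\,\mathcal E$ on $\PP^2$. Since $E+\iota^*E=dh$, it is isomorphic to $\mathcal O(d)$. The isomorphism is unique up to homotopy, because $H^1(\PP^2,\Z)=0$. Over $C$ it becomes $(\mathcal E|_C)^{\otimes2}\simeq\mathcal O_C(d)$. This makes $\mathcal E|_C$ a holomorphic square root $\rho(E)$ of $\mathcal O_C(d)$.

The mapping $\rho:H^2(S,\Z)\to{\rm Pic}(C)$ is a homomorphism and is compatible with parallel transport in families. On ${\rm Pic}(S)$ it is the restriction to $C$. For $\beta\in L^*\setminus L$ the class $\beta+\frac32h$ is integral. Since $K_C=\mathcal O_C(3)$, we obtain theta characteristics
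$$
\kappa_\mu=\rho\big(\beta_\mu+\tfrac32h\big).
$$

Let $r$ be a nodal root. Move $\xi$ along a path in $\D^\circ$ to a general point of $r^\perp$. Then $C$ acquires one node. Let $\delta_r$ be the vanishing cycle on $C$.

\begin{lem}\label{spin}
The mapping $\rho$ induces an isometry $L/2L^*=M/2M\to H_1(C,\FF)$, and $\mu\mapsto\kappa_\mu$ is a bijection from $M/2M$ to the set of theta characteristics. It preserves parity. Modulo $2$, we have
$$
\delta_r\equiv\rho(r),\qquad \mathfrak q_{\kappa_\mu}(\delta_r)\equiv1+(\beta_\mu,r).
$$
\end{lem}

\begin{proof}
Every element of $2L^*$ has the form $2E-(E,h)h$, so $\rho(2L^*)=0$.

Near the node the surface is $z^2=\epsilon-u^2-v^2$. Thus $\delta_r$ bounds a disc in $\PP^2$, whose preimage is a sphere of class $\pm r$. Let $\mathcal E$ have class $x\in L$, and let $s$ trivialize ${\rm Nm}\,\mathcal E$. Choose trivializations $s_+,s_-$ of $\mathcal E$ on the two hemispheres, with $s_+\otimes\iota^*s_-=s$. Along $\delta_r$ we have $s=s_+^2\cdot(s_-/s_+)$, and $s_-/s_+$ has winding number $\pm(x,r)$. The class $\rho(x)$ is the double cover of $C$ defined by $\sqrt s$. Therefore
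\begin{equation}\label{pairing}
\rho(x)\cdot\delta_r\equiv(x,r)\pmod2 .
\end{equation}
The nodal roots generate $L$, so the kernel of $\rho|_L$ is $2L^*$. Both $L/2L^*$ and $H_1(C,\FF)$ have order $2^{20}$. This gives the two bijections. Also $\delta_r\not\equiv0$, because $r\notin2L^*$.

A loop around the discriminant in the space of sextics translates $\beta_\mu$ by $(\beta_\mu,r)r$. It translates $\kappa_\mu$ by $(1+\mathfrak q_{\kappa_\mu}(\delta_r))\delta_r$. Comparing these for all $\mu$, we obtain the two congruences. By (\ref{pairing}), $\rho$ is an isometry.

Finally, $\mathfrak q_{\kappa_\mu}(\rho(x))\equiv(x,x)/2+(\mu,x)$ on $M/2M$, since both quadratic forms refine the same pairing and agree on the $\alpha_j$ and $\alpha_j'$. The form $(x,x)/2$ has Arf invariant $0$. So $\mathfrak q_{\kappa_\mu}$ has Arf invariant $(\mu,\mu)/2$.
\end{proof}

\subsection{A formula of Thomae type}

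Let $\Omega$ be the matrix of $A$-periods of the ten holomorphic forms $x^jy^k\,dx/F_y$ $(j+k\le3)$ on $C$.

\begin{thm}\label{thomae}
There is a constant $k_1\ne0$ such that, for all $\xi\in\D^\circ$ and all even $\mu$,
$$
\theta[\kappa_\mu]^8=k_1(\det\Omega)^4\,\Psi_\mu(\xi)^2 .
$$
\end{thm}

\begin{proof}
Set $G_\mu=\theta[\kappa_\mu]^8/(\det\Omega)^4$. By the theta transformation formula, it is independent of the symplectic basis. It is also unchanged by $SL(3,\C)$. So it is a holomorphic function on $\D^\circ$, and $\Gamma$ permutes the $G_\mu$ as it permutes the $\beta_\mu$. If $\xi$ is multiplied by $\lambda$, then $F$ is multiplied by $\lambda^{-2}$ and $\det\Omega$ by $\lambda^{20}$. Thus $G_\mu$ has degree $-80$, and
$$
\varphi_\mu=G_\mu/\Psi_\mu^2
$$
has degree $0$. We show that $\varphi_\mu$ is holomorphic on $\D'$. It is enough to examine general points of the nodal hyperplanes and of the hyperplanes $v^\perp$ in Lemma \ref{divisor}.

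First, let $\xi(s)$ be a small disc transversal to a nodal hyperplane $r^\perp$ at a general point. Lift it to a holomorphic family of sextics. Near the node, this family is $uv=s^k$ with $k\ge1$. Its monodromy on $L$ is the $k$-th power of the reflection in $r$. It fixes $\xi(s)$, so $k$ is even. Take $A_1=\delta_r$. Our ten forms specialize to a basis of the sections of the dualizing sheaf, so $\det\Omega$ has a finite nonzero limit. By \cite[Chapter III]{Fay}, $\tau_{11}-\frac{k}{2\pi i}\log s$ and the other entries of $\tau$ have finite limits, and the lower block tends to the period matrix of the normalization. Hence
$$
\theta[a;b](0,\tau)=O(|s|^{ka_1/8})\qquad(a_1\in\{0,1\}).
$$
Therefore $G_\mu$ is bounded. If $(\beta_\mu,r)$ is even, then $a_1=1$ by Lemma \ref{spin}, and $G_\mu=O(|s|^2)$. By Lemma \ref{divisor}, $\varphi_\mu$ has no pole along $r^\perp$.

Next, let $v\in\beta_\mu+2L^*$ have norm $-9/2$, and let $\xi\in v^\perp\cap\D^\circ$. The class $E=v+\frac32h$ is algebraic, with $(E,E)=0$ and $(E,h)=3$. The Riemann--Roch theorem gives $h^0(E)\ge2$. Since $(E-3h,h)<0$, no nonzero section of $E$ vanishes on $C$. So $\kappa_\mu=E|_C$ is effective, and $\theta[\kappa_\mu]$ vanishes along $v^\perp$. By Proposition \ref{square}, it vanishes to order at least $2$. Thus $G_\mu$ vanishes to order at least $16$, which is the order of $\Psi_\mu^2$.

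Now the elementary symmetric functions of the $\varphi_\mu$ are $\Gamma$-invariant holomorphic functions of degree $0$ on $\D'$. They give holomorphic functions on $\mathcal V/\C^*$. The complement of this set in $\PP^{27}$ has codimension at least $2$, so they are constant. Hence each $\varphi_\mu$ is constant. The constants are equal by transitivity. They are nonzero because the theta constants do not all vanish.
\end{proof}

\section{A family of real sextics and the fourth roots}

Theorem \ref{thomae} leaves an eighth root of unity undetermined in each theta constant. We fix these on a real subfamily.

\subsection{Curves with $g+1$ ovals}

Let $C$ be a curve of genus $g$ with an antiholomorphic involution $\sigma$ having $g+1$ ovals $A_0,\dots,A_g$. They cut $C$ into two planar domains. Orient the ovals as the boundary of one of them. Let $B_j$ be the double of an arc from $A_0$ to $A_j$ in this domain, oriented by $A_j\cdot B_j=1$. Then $A_j,B_j$ $(1\le j\le g)$ is a symplectic basis with $\sigma_*A_j=A_j$ and $\sigma_*B_j=-B_j$. We call it the standard basis. Its period matrix is $\tau=iH$ with $H$ real \cite[Chapter VI]{Fay}.

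\begin{prop}\label{positive}
In the standard basis, $\theta[a;b](0,\tau)\ge0$ for all $a,b\in\{0,1\}^g$.
\end{prop}

\begin{proof}
We may assume that $[a;b]$ is even. By Koebe's theorem, the planar domain is the upper half plane with $g$ disjoint numbered discs removed. These configurations form a connected real analytic manifold. On it, $\theta[a;b](0,iH)$ is real. By Proposition \ref{square} it is locally $\psi^2$, with $\psi$ a complex valued real analytic function. Then ${\rm Re}\,\psi\cdot{\rm Im}\,\psi=0$, so one factor vanishes identically. Hence the theta constant does not change sign, and it suffices to find one positive value.

Shrink the discs to points $p_1,\dots,p_g$. The normalized differentials tend to $\frac1{2\pi i}\,d\log\frac{p-p_j}{p-\bar p_j}$, up to a common sign. Therefore
$$
H_{jj}\to\infty,\qquad
H_{jk}\to H_{jk}^0=\frac1\pi\log\Big|\frac{p_j-\bar p_k}{p_j-p_k}\Big|>0\quad(j\ne k).
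$$
Put $I=\{j\mid a_j=1\}$ and $J=\{j\mid a_j=b_j=1\}$. Then $|J|$ is even. After multiplication by $\exp(\frac\pi4\sum_{j\in I}H_{jj})$, the theta constant tends to
$$
\sum_{s\in\{\pm1\}^I}\exp\Big(-\frac\pi2\sum_{j<k}s_js_kH_{jk}^0\Big)\prod_{j\in J}(is_j).
$$
Take $p_j=j+i\epsilon$, so that $\frac\pi2H_{jk}^0=\epsilon^2(j-k)^{-2}+O(\epsilon^4)$. Expand the exponential. A term survives the summation only if it contains each $s_j$ $(j\in J)$ to an odd power. So the lowest term in $\epsilon$ is
$$
2^{|I|}\,i^{|J|}(-\epsilon^2)^{|J|/2}\sum\prod_{\{j,k\}}(j-k)^{-2},
$$
where the sum runs over the partitions of $J$ into pairs. This is positive.
\end{proof}

\subsection{The real locus $\Pi$}

Let $\mathcal P\subset N\otimes\R$ be the Weyl chamber defined by $(y,\alpha_j)>0$ for all $j$. A root of $N'\oplus\Z r_0$ which is orthogonal to a positive vector of $N'\otimes\R$ either lies in $N'$ or is $\pm r_0$. So there is one Weyl chamber $\mathcal P'$ of $N'\oplus\Z r_0$ which contains $y+\epsilon r_0$ whenever $y\in N'\otimes\R$, all $(y,\alpha_j')>0$, and $\epsilon>0$ is small enough. Each $\alpha_j'$ defines a wall of $\mathcal P'$. Set
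$$
\Pi=\{y+iy'\mid y\in\mathcal P,\ y'\in\mathcal P',\ (y,y)=(y',y')\}.
$$
After replacing all $\alpha_j'$ by $-\alpha_j'$ if necessary, we have $\Pi\subset\D$.

If a root is orthogonal to $y+iy'$, its two components lie in negative definite even lattices, so one of them is zero. Hence $\Pi\subset\D^\circ$. Note that $\Pi$ is connected and totally real of maximal dimension in $\D$. Its walls are totally real of maximal dimension in the corresponding hyperplanes, so they contain general points of these hyperplanes.

To $\mu\in M/2M$ we attach $a,b\in\{0,1\}^{10}$ by the following congruences modulo $2$:
\begin{equation}\label{label}
\begin{cases}
a_j\equiv1+(\mu,\alpha_{2j-1})&(1\le j\le5),\\
b_j+b_{j+1}\equiv1+(\mu,\alpha_{2j})&(1\le j\le4),\\
b_2\equiv1+(\mu,\alpha_{10}).
\end{cases}
\end{equation}
The entries $a_{5+j},b_{5+j}$ are defined in the same way from the $\alpha_k'$. This is a bijection $\mu\leftrightarrow(a,b)$.

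\begin{prop}\label{ovals}
For $\xi\in\Pi$, the curve $C$ is real and has eleven ovals. They can be numbered so that, in the standard basis, $\kappa_\mu$ has the characteristic {\rm(\ref{label})} for every $\mu$.
\end{prop}

\begin{proof}
Consider the isometry of $H^2(S,\Z)$ which is $1$ on $N$ and $-1$ on its orthogonal complement. It sends $\xi$ to $\bar\xi$ and $h$ to $-h$. By Proposition \ref{torelli} (3), applied to the conjugate surface, it comes from a unique antiholomorphic involution of $S$. This depends continuously on $\xi\in\Pi$ and induces an antiholomorphic involution $\sigma$ of $(\PP^2,C)$.

Let $\alpha$ be one of the twenty roots $\alpha_j,\alpha_j'$. Move $\xi$ inside $\Pi$ to a general point of the wall $\alpha^\perp$. The limit sextic has one node and no automorphisms, and it is equivalent to its conjugate. So we may take it, and a slice through it, to be real. The end of our path then consists of real sextics with local equation $u^2\pm v^2=\epsilon$. We transport the vanishing circle back to $C$, equivariantly for $\sigma$. There are two cases.
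\begin{itemize}
\item[$(+)$] $\sigma_*\delta_\alpha=\delta_\alpha$, and the circle is an oval or has no real point.
\item[$(-)$] $\sigma_*\delta_\alpha=-\delta_\alpha$, and the circle has exactly two real points.
\end{itemize}

By Lemma \ref{spin}, roots adjacent in (\ref{E10}) give cycles with odd intersection number. Since $\sigma$ reverses the intersection form, they are of opposite types. In particular, $C$ has real points. The twenty cycles span $H_1(C,\FF)$, so $\sigma$ acts trivially on this space. For a curve with $n>0$ ovals, the invariant subspace has dimension $g+n-1$ \cite{GH}. Hence $n=11$. The ovals separate $C$ into two halves exchanged by $\sigma$, so every invariant circle has a real point. Thus every circle of type $(+)$ is an oval. Different roots give different ovals, because their classes modulo $2$ differ.

Suppose that $\alpha_3$ is of type $(-)$. Then $\alpha_2,\alpha_4,\alpha_{10}$ give three disjoint ovals, each meeting the circle $\delta_{\alpha_3}$. This is impossible, since that circle has only two real points. So $\alpha_1,\alpha_3,\dots,\alpha_9$ are of type $(+)$, and $\alpha_2,\alpha_4,\dots,\alpha_{10}$ are of type $(-)$. The same holds for the $\alpha_j'$.

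Let $A_j$ and $A_{5+j}$ be the ovals of $\alpha_{2j-1}$ and $\alpha'_{2j-1}$, and let $A_0$ be the remaining one. A cycle of type $(-)$ is an integral combination of the $B_j$. Its intersection numbers with the $A_j$ give
$$
\delta_{\alpha_{2j}}\equiv B_j+B_{j+1}\quad(1\le j\le4),\qquad\delta_{\alpha_{10}}\equiv B_2\pmod2,
$$
and similarly for the $\alpha_j'$. Now (\ref{label}) follows from (\ref{char}) and Lemma \ref{spin}.
\end{proof}

\subsection{The functions $\vartheta[a;b]$}

\begin{df}\label{roots}
Fix $\xi_0\in\Pi$ at which no $\Psi_\mu$ vanishes. Let $\mu$ correspond to $(a,b)$ by {\rm(\ref{label})}. For even $\mu$, set
$$
\vartheta[a;b](\xi)=|\Psi_\mu(\xi_0)|^{1/4}\Big(\frac{\Psi_\mu(\xi)}{\Psi_\mu(\xi_0)}\Big)^{1/4},
$$
taking the branch which is positive at $\xi_0$. For odd $\mu$, set $\vartheta[a;b]=0$.
\end{df}

This definition uses only the lattice $L$ and the product (\ref{Psi}). By Lemma \ref{divisor}, the vector $\vartheta=(\vartheta[a;b])$ is holomorphic on the universal covering of $\D^\circ$.

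\begin{thm}\label{signs}
There is a constant $k_2\ne0$ with the following property. Continue $\vartheta$, the basis of Proposition \ref{ovals} and $(\det\Omega)^{1/2}$ along any path in $\D^\circ$ from $\xi_0$ to $\xi$. Then
$$
\theta[a;b](0,\tau)=k_2(\det\Omega)^{1/2}\,\vartheta[a;b](\xi)\qquad\text{for all }a,b\in\{0,1\}^{10}.
$$
\end{thm}

\begin{proof}
For odd characteristics both sides vanish. For even ones, Theorem \ref{thomae} and Proposition \ref{ovals} give the identity with a constant $k_{a,b}$ whose absolute value is independent of $(a,b)$. At $\xi_0$, both $\theta[a;b](0,\tau)$ and $\vartheta[a;b]$ are positive, by Proposition \ref{positive}. So the argument of $k_{a,b}$ is independent of $(a,b)$ too.
\end{proof}

\section{The theta expression of the inverse period mapping}

Put $g=10$. Let $Z=(Z[a;b])$ be a vector indexed by $a,b\in\{0,1\}^g$. We extend the indices by $Z[a+2k;b+2l]=(-1)^{a\cdot l}Z[a;b]$. We call $Z$ even or odd if it is supported on the even or odd characteristics. The coordinatewise product is written $Z*Z'$.

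For $d\in\{0,1\}^g$ and $u,v\in(\Z/4\Z)^g$ with $u\equiv v\pmod2$, set
$$
Q_{u,v}^d(Z)=\sum_{b\in\{0,1\}^g}i^{-u\cdot b}\,Z\Big[\frac{u+v}2;b+d\Big]\,Z\Big[\frac{u-v}2;b\Big].
$$
Let $\xi\in\D^\circ$, and let $\vartheta=\vartheta(\xi)$ be any branch of the vector in Definition \ref{roots}. Let $R$ run over the symmetric bilinear forms given by
\begin{equation}\label{riemann}
R(Z,Z)=Q_{u,v}^d(Z)\,Q_{u',v'}^d(\vartheta)-Q_{u,v'}^d(Z)\,Q_{u',v}^d(\vartheta),
\end{equation}
where $u\equiv v\equiv u'\equiv v'\pmod2$. These are Riemann's quadrics.

\begin{lem}\label{abelian}
Let $\tau$ be as in Theorem \ref{signs}. The quadrics {\rm(\ref{riemann})} generate the ideal of the image of $\zeta\mapsto\theta(\zeta)=(\theta[a;b](\zeta,\tau))\in\PP^{4^g-1}$.
\end{lem}

\begin{proof}
This mapping embeds $\C^g/2(\Z^g+\tau\Z^g)$ by the complete linear system of four times a principal polarization. So the ideal is generated by quadrics \cite[Theorem 7.4.1]{BL}. Put
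$$
f_u^d(\zeta)=\sum_{n\in2\Z^g+u/2}\exp\Big(\frac{\pi i}2({}^tn\tau n+n\cdot d)+2\pi i\,n\cdot\zeta\Big).
$$
Multiply two theta series with indices $n,n'$, and pass to the indices $n\pm n'$. The sum over $b$ selects $n+n'\in2\Z^g+u/2$, and we obtain
\begin{equation}\label{addition}
Q_{u,v}^d(\theta(\zeta))=2^gf_u^d(\zeta)f_v^d(0).
\end{equation}
The $Q^d_{u,v}$ span all quadratic forms, by Fourier inversion in $b$. The $f_u^d$ are linearly independent, as their Fourier series show. For fixed $d$ and $v\bmod2$, the $f_v^d$ span a translate of the space of second order theta functions, which has no base point. So they do not all vanish at $0$. It follows that the quadrics through the image are spanned by the forms $f_{v'}^d(0)Q^d_{u,v}-f_v^d(0)Q^d_{u,v'}$.

By Theorem \ref{signs}, $\vartheta$ is proportional to $\theta(0)$. So, up to a nonzero constant, (\ref{riemann}) is such a form multiplied by $f^d_{u'}(0)$. This factor is nonzero for some $u'$.
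\end{proof}

For odd vectors $Z_1,Z_3$ and an even vector $Z_2$, we consider the three successive linear systems
\begin{equation}\label{linear}
R(\vartheta,Z_1)=0,\qquad 2R(\vartheta,Z_2)=-R(Z_1,Z_1),\qquad R(\vartheta,Z_3)=-R(Z_1,Z_2).
\end{equation}
Let $T$ be the space of solutions of the first, and let $T*T$ be the span of the products of two elements of $T$.

The quartics in the next theorem are the leading terms of the second order theta functions which vanish to order four at the origin. Their use for recovering a curve goes back to Dubrovin \cite{Du} and Beauville and Debarre \cite{BD}; see also \cite{ACE}.

\begin{thm}\label{main}
For every $\xi\in\D^\circ$, the surface $S(F)$ with period $\xi$ is obtained from the products $\vartheta[a;b](\xi)$ as follows.

{\rm(1)} The space $T$ has dimension $10$. For $Z_1\in T$ the system {\rm(\ref{linear})} is solvable, and $Z_3\bmod T$ is a well-defined cubic function of $Z_1$.

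{\rm(2)} The quartic equations
\begin{equation}\label{quartic}
Z_1*Z_3\equiv0\pmod{T*T}
\end{equation}
define, as a subset of $\PP(T)$, the canonical model of the curve $F=0$.

{\rm(3)} Let $I$ be the space of quadrics on $T$ which vanish on this set. Let $I'\subset I$ be the smallest subspace such that $I'\otimes T^*$ contains the kernel of $I\otimes T^*\to{\rm Sym}^3T^*$. Then $\dim I=28$ and $\dim I'=27$. For any $G\in I\setminus I'$,
$$
S(F)\simeq\big\{(Z_1:z)\in\PP(T\oplus\C)\ \big|\ z^2=G(Z_1),\ \ G'(Z_1)=0\ \ (G'\in I')\big\}.
$$
The quadrics of $I'$ define a cubic Veronese surface. If $\nu$ is its parametrization by ternary cubics, then $F=G\circ\nu$ up to a linear change of coordinates.
\end{thm}

\begin{proof}
(1) Write the odd part of $\theta(\zeta)$ as $\ell(\zeta)+\ell_3(\zeta)+\cdots$, with $\ell$ linear and $\ell_3$ cubic. The system (\ref{linear}) says that
$$
Z(s)=\vartheta+sZ_1+s^2Z_2+s^3Z_3
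$$
satisfies $R(Z(s),Z(s))\equiv0\pmod{s^4}$. By Lemma \ref{abelian}, the cone defined by the quadrics is smooth at $\vartheta$, with local coordinates $(\lambda,\zeta)\mapsto\lambda\theta(\zeta)$. So $Z(s)\equiv\lambda(s)\theta(\zeta(s))$ for unique jets with $\zeta(0)=0$. The parities of the $Z_j$ mean that $\lambda=\lambda_0+\lambda_2s^2$ and $\zeta=s\zeta_1+s^3\zeta_3$. Thus the solutions have
$$
Z_1=\lambda_0\ell(\zeta_1),\qquad Z_3=\lambda_0\ell_3(\zeta_1)+\ell(\lambda_0\zeta_3+\lambda_2\zeta_1),
$$
where $\lambda_0\neq0$ is fixed and $\zeta_1,\zeta_3,\lambda_2$ are arbitrary. The same argument modulo $s^2$ shows that $\ell:\C^g\to T$ is an isomorphism.

(2) Let $\Theta_0$ be the space of second order theta functions vanishing at $0$. Let $\Theta_{00}$ be the subspace of those vanishing to order at least $4$. For $u\equiv v\equiv0\pmod2$, the form $Q^0_{u,v}-Q^0_{v,u}$ is a combination of squares of odd coordinates. By (\ref{addition}), its value at $\theta(\zeta)$ is $2^g\big(f_u^0(\zeta)f_v^0(0)-f_v^0(\zeta)f_u^0(0)\big)$, and these functions span $\Theta_0$. Hence the squares $\theta[m](\zeta)^2$ with $m$ odd span $\Theta_0$.

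A combination $\sum\gamma_m\theta[m]^2$ lies in $\Theta_{00}$ exactly when the functional $(\gamma_m)$ annihilates $T*T$. Its quartic term is twice the value of this functional on $\ell*\ell_3$. So (\ref{quartic}) says that the quartic terms of all elements of $\Theta_{00}$ vanish at $\zeta_1$.

Let $\mathbf w$ be the vector of normalized differentials on $C$, and let $\mathsf E$ be the prime form. For odd $m$ and $p,p'\in C$, we have \cite[Chapter II]{Fay}
$$
\theta[m]\Big(\int_p^{p'}\mathbf w\Big)^2=\mathsf E(p,p')^2\,\ell[m](\mathbf w(p))\,\ell[m](\mathbf w(p')).
$$
Both sides are zero when $m$ is singular. Therefore every element of $\Theta_{00}$ vanishes at $\int_p^{p'}\mathbf w$. Letting $p'\to p$, we see that its quartic term vanishes on the canonical curve.

Conversely, let $\varepsilon$ be a double point of the divisor of $\theta[0;0]$, with quadric tangent cone $K_\varepsilon$. Then $\theta[0;0](\varepsilon+\zeta)\,\theta[0;0](\varepsilon-\zeta)$ lies in $\Theta_{00}$ and has quartic term $K_\varepsilon^2$. For a non-hyperelliptic curve of genus at least $4$, the $K_\varepsilon$ span all quadrics through the canonical curve (Green \cite{Gre}). A smooth plane sextic has genus $10$ and gonality $5$, so these quadrics cut out the canonical curve by the Enriques--Petri theorem. This proves (2).

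(3) The canonical embedding of $C$ is the restriction of the cubic Veronese embedding $\nu$. The quadrics through $\nu(\PP^2)$ cut out this surface, and they form an irreducible $SL(3,\C)$-module $I_\nu$ of dimension $27$. We have $I=I_\nu\oplus\C G$, where $G\circ\nu=F$.

Restricting a linear syzygy of $I$ to $\nu(\PP^2)$, we see that the coefficient of $G$ is zero. So $I'\subset I_\nu$, and $I'$ is invariant under $SL(3,\C)$. It is nonzero, because $27\cdot10>220=\dim{\rm Sym}^3T^*$. Hence $I'=I_\nu$. The surface in the statement is therefore the double cover of $\nu(\PP^2)$ given by $z^2=F$.
\end{proof}

\begin{cor}\label{rational}
{\rm(1)} Every quotient of two invariants of the same degree of $F$, regarded as a function of the period, is a rational function of the $\vartheta[a;b]$, determined by Theorem \ref{main}. These quotients are all the modular functions for $\Gamma$.

{\rm(2)} For $\xi\in\D'$, the sextic with period $\xi$ is determined by the limit in $\PP^{27}/\!\!/SL(3,\C)$ of the sextics which Theorem \ref{main} gives at nearby points of $\D^\circ$.
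\end{cor}

\begin{proof}
(1) Let $k$ be the field generated over $\C$ by the quotients of the $\vartheta[a;b]$. Theorem \ref{main} uses only linear algebra and the radical of an ideal. These operations can be performed over $k$, and they commute with specialization at a general $\xi$. So the polarized surface is defined over $k$, and the absolute invariants of its branch curve lie in $k$. The last assertion follows from Proposition \ref{torelli} (1).

(2) This follows from the continuity and the stability in Proposition \ref{torelli} (1).
\end{proof}

\begin{rem}
Shah's weighted blow-up of $\PP^{27}/\!\!/SL(3,\C)$ at the triple conic contains all of $\D/(\C^*\times\Gamma)$ \cite{Sh,Lo}. Taking the limit there gives the remaining, unigonal, $K3$ surfaces of degree two.
\end{rem}

\begin{rem}
A general member of (\ref{nagano}) has the branch curve
$$
w\,(p_0w^2x^3+p_1x^2y^3+p_2wx^2y^2+p_3wxy^3+p_4wy^4)=0 .
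$$
Its singular points are the three coordinate points, of types $E_7$, $A_3$ and $E_6$. So this form is unique up to scaling of the coordinates, and Corollary \ref{rational} (2) gives
$$
X=-25\,\frac{p_0p_1p_3}{p_2^3},\qquad Y=12500\,\frac{p_0^2p_1^2p_4}{p_2^5}
$$
as functions of the period. On this surface the expression of \cite{Na} is much shorter than ours, and we do not rederive it.

For any real quadratic field $K$, give $\mathcal O_K$ twice its norm form and embed $U\oplus\mathcal O_K$ in $L$. This embeds $\mathbb H\times\mathbb H$ in $\D/\C^*$. Rational isometries are dense in the real orthogonal group, so one of them moves the image out of all root hyperplanes and all zero divisors of the $\Psi_\mu$. Then the $\Psi_\mu^2$ restrict to Hilbert modular forms of weight $80$ for a congruence subgroup of $SL(2,\mathcal O_K)$. Theorem \ref{main} inverts the period mapping of the resulting two-parameter family at its general point, without any limit.
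\end{rem}

\begin{thebibliography}{99}

\bibitem{ACE} D. Agostini, T. \"O. \c{C}elik and D. Eken, \emph{Numerical reconstruction of curves from their Jacobians}, arXiv:2103.03138.

\bibitem{BD} A. Beauville and O. Debarre, \emph{Sur les fonctions th\^eta du second ordre}, in: Arithmetic of complex manifolds, Lecture Notes in Math. 1399, Springer, 1989.

\bibitem{BL} C. Birkenhake and H. Lange, \emph{Complex abelian varieties}, 2nd ed., Springer, 2004.

\bibitem{Bo} R. E. Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. 132 (1998).

\bibitem{CD} A. Clingher and C. F. Doran, \emph{Lattice polarized K3 surfaces and Siegel modular forms}, Adv. Math. 231 (2012).

\bibitem{CMW1} A. Clingher, A. Malmendier and B. Williams, \emph{K3 surfaces and orthogonal modular forms}, arXiv:2411.05970.

\bibitem{CMW2} A. Clingher, A. Malmendier and B. Williams, \emph{On the Vinberg family of K3 surfaces}, arXiv:2606.07849.

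\bibitem{CMW3} A. Clingher, A. Malmendier and B. Williams, \emph{Orthogonal modular forms and E-string limits for $U\oplus D_8(-1)$-polarized K3 surfaces}, arXiv:2609.37420.

\bibitem{Du} B. A. Dubrovin, \emph{Theta functions and non-linear equations}, Russian Math. Surveys 36 (1981).

\bibitem{EK} N. Elkies and A. Kumar, \emph{K3 surfaces and equations for Hilbert modular surfaces}, Algebra Number Theory 8 (2014).

\bibitem{Fay} J. Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem{vG} B. van Geemen, \emph{Some remarks on Brauer groups of K3 surfaces}, Adv. Math. 197 (2005).

\bibitem{Gre} M. Green, \emph{Quadrics of rank four in the ideal of a canonical curve}, Invent. Math. 75 (1984).

\bibitem{Gri} V. Gritsenko, \emph{Reflective modular forms and applications}, Russian Math. Surveys 73 (2018).

\bibitem{GH} B. Gross and J. Harris, \emph{Real algebraic curves}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981).

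\bibitem{Hu} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge Univ. Press, 2016.

\bibitem{Jo} D. Johnson, \emph{Spin structures and quadratic forms on surfaces}, J. London Math. Soc. 22 (1980).

\bibitem{Lo} E. Looijenga, \emph{Compactifications defined by arrangements, II}, Duke Math. J. 119 (2003).

\bibitem{Ma} S. Ma, \emph{Mukai models and Borcherds products}, arXiv:1909.03946.

\bibitem{MY} S. Ma and K.-I. Yoshikawa, \emph{K3 surfaces with involution, equivariant analytic torsion, and automorphic forms on the moduli space IV}, arXiv:1506.00437.

\bibitem{Mat} K. Matsumoto, \emph{Theta functions on the bounded symmetric domain of type $I_{2,2}$ and the period map of a 4-parameter family of K3 surfaces}, Math. Ann. 295 (1993).

\bibitem{Na} A. Nagano, \emph{A theta expression of the Hilbert modular functions for $\sqrt5$ via the periods of K3 surfaces}, arXiv:1604.03149.

\bibitem{NS} A. Nagano and H. Shiga, \emph{Geometric interpretation of Hermitian modular forms via Burkhardt invariants}, arXiv:2004.08081.

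\bibitem{Sa} K. Sakai, \emph{F-theory on K3 surfaces and orthogonal modular forms}, arXiv:2609.10669.

\bibitem{Sh} J. Shah, \emph{A complete moduli space for K3 surfaces of degree 2}, Ann. of Math. 112 (1980).

\bibitem{SB} N. I. Shepherd-Barron, \emph{Thomae's formulae for non-hyperelliptic curves and spinorial square roots of theta-constants on the moduli space of curves}, arXiv:0802.3014.

\bibitem{Ts} S. Tsuyumine, \emph{Thetanullwerte on a moduli space of curves and hyperelliptic loci}, Math. Z. 207 (1991).

\bibitem{Vi} E. B. Vinberg, \emph{Some arithmetical discrete groups in Loba\v{c}evski\u{\i} spaces}, in: Discrete subgroups of Lie groups and applications to moduli, Oxford Univ. Press, 1975.

\end{thebibliography}
\end{document}
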